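# Sharp decay of correlations in long-range Ising ferromagnets up to the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Ising ferromagnet on $\mathbb Z^d$ with couplings $J(x)\asymp|x|^{-d-\alpha}$. We prove that the truncated two-point function is of order $J(x)$ in every nonzero field, and in zero field for every $\beta>\beta_c$. For regular $J$ it is asymptotic to $\beta\chi^2J(x)$. The only exception is $d=\alpha=1$ in zero field, where the statement is known to fail. The upper bound was previously known in these regimes only for large field or large $\beta$.

## 1. Results

Let $d\ge1$ and $\alpha>0$, and let $|\cdot|$ be the sup norm. Let $J_{uv}=J(v-u)$, where $J(0)=0$, $J(-x)=J(x)$ and
$$c_0|x|^{-d-\alpha}\le J(x)\le C_0|x|^{-d-\alpha}\qquad(x\neq0),\tag{1}$$
with $c_0>0$. For $\beta>0$ and $h\ge0$, let $\langle\cdot\rangle$ be the plus state for the weight
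$$\exp\Big(\beta\sum_{\{u,v\}}J_{uv}\sigma_u\sigma_v+h\sum_u\sigma_u\Big).$$
Let $\beta_c=\beta_c(J)$ be the threshold for $\langle\sigma_0\rangle>0$ at $h=0$. It is infinite when $d=1$ and $\alpha>1$. Put
$$G(x)=\langle\sigma_0\sigma_x\rangle-\langle\sigma_0\rangle\langle\sigma_x\rangle,\qquad \chi=\sum_xG(x).$$

**Previous results.**

- Iagolnitzer and Souillard [13] proved $G\ge cJ$ in 1977. They proved a matching upper bound for large $h$ and conjectured it for all $h\ne0$. For general $h>0$ their bound was $C|x|^{d-\alpha+\varepsilon}$. See the account in [1].
- For $h=0$ and $\beta<\beta_c$, sharp asymptotics are due to Newman and Spohn [21]. Aoun [3] extended them to Potts models.
- For $h=0$ and $\beta>\beta_c$, the bound $G\le CJ$ was known only for sufficiently large $\beta$, by cluster expansions. It is due to Imbrie [14] for $d=\alpha=1$, to Affonso, Bissacot, Maia, Rodrigues and Welsch [1] for $d\ge2$, and to Bissacot and Corsini [5] for $d=1$.
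- For $d=\alpha=1$, Imbrie and Newman [15] found an intermediate ordered phase in which $G\le CJ$ fails.
- For the nearest-neighbour model, exponential decay for all $\beta>\beta_c$ was proved by Duminil-Copin, Goswami and Raoufi [6]. A simpler proof is in [12].

**Theorem 1.** *Assume (1). Suppose that either $h>0$, or $h=0$, $\beta>\beta_c$ and $(d,\alpha)\ne(1,1)$. Then there are $c,C>0$ such that*
$$cJ(x)\le G(x)\le CJ(x)\qquad(x\ne0).$$
*In particular $\chi<\infty$. If moreover $J(x+y)/J(x)\to1$ as $|x|\to\infty$ for each fixed $y$, then*
$$\lim_{|x|\to\infty}G(x)/J(x)=\beta\chi^2 .$$

This proves the Iagolnitzer–Souillard conjecture for these couplings. It also shows that, in the class (1), the Imbrie–Newman phase occurs only at $d=\alpha=1$. In particular it does not occur in the Dyson model with $0<\alpha<1$.

Along the way we prove a truncation theorem. Let $J^r(x)=J(x)\mathbf 1_{|x|\le r}$.

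**Theorem 2.** *Assume (1) and $d\ge2$. Then $\beta_c(J^r)\to\beta_c(J)$ as $r\to\infty$.*

**Method.** Our starting point is the weak-decay renormalisation of Mönch [20], which builds on Berger [4]. When $\alpha<d$, long edges merge clusters even if these have sublinear size. One may therefore discard most boxes at every scale, and Markov's inequality can replace independence. We apply this idea to the FK-Ising model, with sprinkling in place of Mönch's conditional FKG step.

We deduce that magnetic order survives near an arbitrary deleted finite set. For $\alpha\ge d\ge2$, a correlation inequality takes the place of the renormalisation. We then write $G$ as a sum over walks along which two independent copies of the model disagree. Such a walk forces an interface in an auxiliary ferromagnet, and the surviving order makes this interface expensive.

Constants $c,C>0$ may depend on $d,J,\beta,h$ and may change from line to line.

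## 2. Tools

A *system* consists of finitely many free spins, some frozen spins, and summable pair couplings $K_e\ge0$. A field is a coupling to a frozen vertex. Frozen spins are $+1$ unless stated otherwise. We use Griffiths' inequalities (GKS) freely. In particular,
$$\langle\sigma_u\rangle\ge\tanh(K_{uv})\langle\sigma_v\rangle.\tag{2}$$

We need two inequalities of Lebowitz, and recall their proofs.

**First inequality [17].** Let $\langle\cdot\rangle'$ have couplings $0\le K'\le K$ and frozen spins of arbitrary signs. Then
$$\langle\sigma_A\sigma_B\rangle-\langle\sigma_A\sigma_B\rangle'\ge\big|\langle\sigma_A\rangle\langle\sigma_B\rangle'-\langle\sigma_B\rangle\langle\sigma_A\rangle'\big|.\tag{3}$$
Take independent samples $\sigma,\sigma'$ of the two systems. Given $\tau=\sigma\sigma'$, the spins $\sigma$ form a ferromagnet. So $\sigma_A\sigma_B(1-\tau_A\tau_B)(1\pm\tau_B)$ has nonnegative mean, which is (3).

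**Second inequality [16, 7].** For two systems with the same pair couplings and with fields $|h'_v|\le h_v$,
$$\operatorname{Cov}_h(\sigma_u,\sigma_v)\le\operatorname{Cov}_{h'}(\sigma_u,\sigma_v).\tag{4}$$
Take independent $\sigma^1,\sigma^3$ with field $h$ and $\sigma^2,\sigma^4$ with field $h'$. Let $y^1,\dots,y^4$ be their half-sums with signs $(+,+,+,+)$, $(+,+,-,-)$, $(+,-,+,-)$ and $(-,+,+,-)$. The exponent of the joint weight is a polynomial in $y$ with nonnegative coefficients. At each site, $y$ takes the eight values $\pm2e_i$ and the eight sign vectors with product $1$. So all single-site mixed moments are nonnegative. Hence $y^2_uy^4_v$ has nonnegative mean, which is (4).

The next lemma is a form of the Lebowitz–Pfister bound on surface tension [18].

**Lemma 3.** *Split the frozen vertices into $V_+$ and $V_-$. Let $\Psi=\log(Z^{++}/Z^{+-})$, where in $Z^{+-}$ the spins of $V_-$ are $-1$. Then $\Psi$ is nondecreasing in each coupling. For $0<\lambda<1$,*
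$$\Psi\ge2(1-\lambda)\min_S\sum_{u\in S,\,v\notin S}K_{uv}\mu_u\mu_v .$$
*Here $S$ ranges over sets containing $V_-$ and disjoint from $V_+$, and $\mu$ is the magnetisation of the $++$ system with couplings $\lambda K$.*

*Proof.* Let $f_v=\langle\sigma_v\rangle^{+-}/\langle\sigma_v\rangle^{++}$, or $0$ if the denominator vanishes. By (3),
$$\partial\Psi/\partial K_{uv}\ge\langle\sigma_u\rangle^{++}\langle\sigma_v\rangle^{++}|f_u-f_v|\ge0 .$$
For $-1\le y<1$, the set $\{f\le y\}$ is an allowed set $S$. Integrating over $y$ and using GKS, we see that $\frac{d}{ds}\Psi(sK)$ is at least twice the stated minimum for $s\ge\lambda$. Since $\Psi(0)=0$, the bound follows. ∎

**FK-Ising measures.** We use standard properties of the random-cluster measure with $q=2$ and $p_e=1-e^{-2\beta J_e}$ [10]. Given all other edges, $e$ is open with probability at least $\tanh(\beta J_e)$. Splitting each edge into two parallel edges therefore gives the following.

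**(S)** For $\beta'<\beta$, the measure at $\beta$ dominates $\omega\cup\eta$. Here $\omega$ has the law at $\beta'$, and $\eta$ is an independent Bernoulli percolation with parameters $\tanh((\beta-\beta')J_e)$.

For $\beta>\beta_c$, the free infinite-volume measure is ergodic and has a unique infinite cluster. It percolates because it equals the wired measure [22], and uniqueness is from [9].

For finite $F\subset\mathbb Z^d$, let $m_v^F(\beta)$ be the magnetisation in the zero-field plus state after deleting all edges that touch $F$. Thus $m^F=0$ on $F$. By GKS, $m^F$ decreases as $F$ grows. It is at least the probability that $v$ is in an infinite cluster under the free FK measure on $\mathbb Z^d\setminus F$.

## 3. The weak-decay renormalisation

In this section and the next, $h=0$.

**Lemma 4.** *Let $\alpha<d$ and $\beta>\beta_c$. For all $\varepsilon,M>0$ there are $\ell,n$ with $n^2\ell^{-d-\alpha}\ge M$ such that the free FK measure on a cube of side $\ell$ has a cluster of at least $n$ vertices with probability at least $1-\varepsilon$.*

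*Proof.* Fix $\beta'\in(\beta_c,\beta)$, and let $\theta>0$ be the density of the infinite cluster at $\beta'$. In (S), $\eta$ dominates a union of independent Bernoulli percolations $\eta_1,\eta_2,\dots$ with parameters $1-\exp(-c2^{-j}J_e)$. Choose $\delta>0$ with $(1+\delta)(d+\alpha)<2d$, and put
$$L_j=\lceil L_{j-1}^{\delta}\rceil L_{j-1},\qquad n_j=\tfrac\theta2\,2^{-j(j+1)/2}L_j^d .$$

Take $L_0$ large and then $k$ large. Consider the free measure at $\beta'$ on the $k$-neighbourhood of a cube of side $L_0$. By ergodicity, uniqueness and weak convergence, with probability at least $1-\varepsilon/8$ some cluster contains at least $n_0$ vertices of the cube.

Now let $\omega$ have the free law at $\beta'$ on the $k$-neighbourhood of a cube of side $L_i$. Partition this cube into nested cubes of sides $L_j$, $j\le i$. Call a cube of side $L_j$ *alive* if at least $n_j$ of its vertices lie in one cluster of $\omega\cup\eta_1\cup\dots\cup\eta_j$. Let $\varepsilon_j$ be the largest probability that such a cube is not alive. By monotonicity in the domain, $\varepsilon_0\le\varepsilon/8$.

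By Markov's inequality, at least a fraction $2^{-j}$ of the subcubes of a cube of side $L_j$ are alive, except with probability $\varepsilon_{j-1}/(1-2^{-j})$. In that case the cube is alive if $\eta_j$ joins every pair of the corresponding vertex sets. Hence
$$\varepsilon_j\le\frac{\varepsilon_{j-1}}{1-2^{-j}}+L_j^{2d}\exp\Big(-c\,2^{-j^2}L_{j-1}^{2d-(1+\delta)(d+\alpha)}\Big).$$
Since $L_j\ge L_0^{(1+\delta)^j}$, the last terms sum to at most $\varepsilon/8$ for large $L_0$, independently of $k$ and $i$. As $\prod_{j\ge1}(1-2^{-j})^{-1}<4$, we get $\varepsilon_i\le\varepsilon$. Take $\ell=L_i+2k$ and $n=n_i$ with $i$ large. ∎

**Block comparison.** Tile $\mathbb Z^d$ by cubes of side $\ell$, indexed by $\mathbb Z^d$. On any union of these cubes, the free FK measure dominates the product of the free measures in the cubes and Bernoulli percolation with parameters $\tanh(\beta J_e)$ between cubes.

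Call a cube *occupied* if it has a cluster of at least $n$ vertices, and select one such cluster. The selected clusters dominate an independent site–bond percolation with
$$\text{site probability }1-\varepsilon,\qquad\text{bond probabilities }1-\exp(-cM|i-j|^{-d-\alpha}).\tag{5}$$
Here $c$ does not depend on $\varepsilon$ or $M$.

**Proof of Theorem 2.** GKS gives $\beta_c(J^r)\ge\beta_c(J)$. Fix $\beta>\beta_c(J)$. We show that $J^r$ is magnetised at $\beta$ for large $r$.

If $\alpha<d$, choose $\varepsilon,M$ so that the nearest-neighbour part of (5) percolates. The comparison for this part uses only edges of length at most $2\ell$, so it also holds for $J^{2\ell}$.

If $\alpha\ge d\ge2$, then $\sum_y|y|J(y)<\infty$. We trade long edges for short ones, as Meester and Steif did for percolation [19]. Fix $\beta'\in(\beta_c,\beta)$ and let $m>0$ be the magnetisation at $\beta'$. Let $\varepsilon$ be $\beta-\beta'$ times the smallest nearest-neighbour value of $J$. In a finite set $\Lambda$ with plus boundary condition, consider the couplings
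$$K^s=\beta'J^r+(1-s)\beta'(J-J^r)+s\varepsilon\mathbf 1_{\rm n.n.},\qquad 0\le s\le1 .$$

Suppose that at a given $s$ all magnetisations are at least $m/2$. Fix $z\in\Lambda$ and write $I(f)=\operatorname{Cov}(\sigma_z,f)$. Apply (3) to the systems with and without a small extra field at $z$. Letting this field tend to zero gives
$$I(\sigma_A\sigma_B)\ge\langle\sigma_A\rangle\langle\sigma_B\rangle\left|\frac{I(\sigma_A)}{\langle\sigma_A\rangle}-\frac{I(\sigma_B)}{\langle\sigma_B\rangle}\right| .$$
Let $u=z_0,\dots,z_k=v$ be a shortest nearest-neighbour path. Take $\sigma_A=\sigma_u\sigma_{z_i}$ and $\sigma_B=\sigma_u\sigma_{z_{i+1}}$, whose means are at least $m^2/4$. Telescoping yields
$$I(\sigma_u\sigma_v)\le16m^{-4}\sum_iI(\sigma_{z_i}\sigma_{z_{i+1}}).$$
Choose the paths covariantly under translations and sum over $u,v$. We obtain
$$\frac{d}{ds}\langle\sigma_z\rangle\ge\Big(\varepsilon-16m^{-4}\beta'\sum_{|y|>r}d|y|J(y)\Big)\sum_{uv\ {\rm n.n.}}I(\sigma_u\sigma_v).$$
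This is nonnegative for large $r$, uniformly in $\Lambda$ and $z$. At $s=0$ all magnetisations are at least $m$, so by continuity they remain so up to $s=1$. Since $K^1\le\beta J^r$, we conclude by GKS. ∎

In dimension one truncation destroys order, and we use the following lemma instead.

**Lemma 5.** *Let $d=1$, $\alpha<1$ and $\beta>\beta_c$. There are $\delta\in(0,1)$ and $c>0$ such that $m^F_v(\beta)\ge c$ whenever*
$$|F\cap[v,v+n)|\le\delta n\quad\text{for all }n\ge1.\tag{6}$$

*Proof.* Use (5) on the blocks $[v+(i-1)\ell,v+i\ell)$, $i\ge1$, with $\varepsilon,M$ chosen below. Put $\delta=1/(16\ell)$ and delete the blocks that meet $F$. At most $n/16$ of the first $n$ blocks are deleted.

Fix $\nu\in(\frac{1+\alpha}2,1)$. For a dyadic interval $I$ of block indices, let $Y(I)$ be the size of the largest cluster of (5) within $I$. Say that $I$, with $|I|\ge2$, *fails* if the largest clusters of its two halves both have size at least $\varepsilon|I|^\nu$ but no bond joins them. Ties are broken by a fixed rule.

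Each bond joins the two halves of exactly one dyadic interval. Reveal the sites first, and then the bonds, treating each interval after its halves. This shows that the failure indicators are dominated by independent Bernoulli variables $\xi_I$, independent of the sites, with means $\exp(-cM\varepsilon^2|I|^{2\nu-1-\alpha})$.

If $I',I''$ are the halves of $I$, then
$$Y(I)\ge Y(I')+Y(I'')-\varepsilon|I|^\nu-|I|\xi_I .$$
Iterating, for $n=2^j$ we get $Y([1,n])\ge n-n/16-C\varepsilon n-U_n$, where
$$U_n=\#\{\text{vacant sites in }[1,n]\}+\sum_{I\subset[1,n]}|I|\xi_I .$$
Take $\varepsilon$ small, and then $M$ so large that the mean and variance of $U_n$ are at most $2\varepsilon n$ for all $n$. Chebyshev's inequality gives $P(Y([1,n])\le3n/4)\le C\varepsilon/n$.

So with probability at least $1/2$, $Y([1,n])>3n/4$ for all $n=1,2,4,\dots$. Consecutive largest clusters then intersect, so the first block belongs to an infinite cluster. Hence some $z$ in the first block has $m_z^F\ge1/(2\ell)$. Now apply (2). ∎

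## 4. Order near a deleted set

Assume $\beta>\beta_c$ and $(d,\alpha)\ne(1,1)$. Fix $\beta_1\in(\beta_c,\beta)$ and write $m^F=m^F(\beta_1)$. Let $\partial T$ be the set of vertices outside $T$ with a nearest neighbour in $T$. Define
$$D(F)=\inf_{T\supset F\text{ finite}}\Big[\sum_{v\in\partial T}(m_v^F)^2+\sum_{u\in T,\,v\notin T}J_{uv}m_u^Fm_v^F\Big].$$

**Proposition 6.** *There are $c,\kappa>0$ and an integer $Q$ such that the following hold whenever $1\le|F|\le N$.*

*(a) For each $u\in F$ there is $z\notin F$ with $|z-u|\le QN$ and $m_z^F\ge c$.*

*(b) If $d\ge2$, then $D(F)\ge c|F|^\kappa$.*

*(c) If $d=1$, all but at most $QN$ sites $v$ have $m^F_v\ge c$. If $F$ contains $k$ points at mutual distances greater than $QN$, then $D(F)\ge c\min(k,N^{1-\alpha})$.*

*Proof for $d\ge2$.* Choose $\beta_c<\beta_3<\beta_2<\beta_1$. By Theorem 2, choose $r$ with $\beta_c(J^r)<\beta_3$. Let $\tilde m^T$ be the analogue of $m^T$ for $J^r$.

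*Step 1.* We show that every finite $T$ satisfies
$$\sum_{v\in\partial T}\tilde m_v^T(\beta_2)\ge c|T|^{1-1/d}.\tag{7}$$
Take couplings $\beta_2J^r$ in a large box $\Lambda$, with plus boundary condition and with $T$ frozen. Let $Z(s)$ be the partition function when the couplings between $T$ and $T^c$ are multiplied by $s$. Put $\psi(s)=\log Z(s)-\log Z(-s)$.

Apply Lemma 3 with $V_-=T$ and $\lambda=\beta_3/\beta_2$. By GKS, $\mu$ is at least the spontaneous magnetisation of $J^r$ at $\beta_3$. The isoperimetric inequality then gives $\psi(1)\ge c|T|^{1-1/d}$.

By (4), $\psi''(s)\le0$ for $s\ge0$. This is the concavity of the wall free energy used by Fröhlich and Pfister [8]. Since $\psi(0)=0$, we have $\psi(1)\le\psi'(0)$. Letting $\Lambda\uparrow\mathbb Z^d$ gives
$$\sum_{u\in T,\,v\notin T}J^r_{uv}\,\tilde m_v^T(\beta_2)\ge c|T|^{1-1/d}.$$
Each $v$ contributing to this sum is joined to $\partial T$ by a nearest-neighbour path outside $T$ of length at most $dr$. So (2) gives (7).

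*Step 2.* We show that there is $p\in(1,2)$, independent of $T$ and $v$, with
$$\tilde m_v^T(\beta_2)\le\tilde m_v^T(\beta_1)^p.\tag{8}$$
This is a steepness estimate of Grimmett–Piza type [11]. Let $\phi_b$ be the FK measure for $bJ^r$ on $\Lambda\setminus T$, wired outside $\Lambda$. Let $\mathcal A=\{v\leftrightarrow\Lambda^c\}$, which we may assume is nonempty. Let $H(\omega)$ be the least number of edges that must be added to $\omega$ to obtain $\mathcal A$. Put $b_*=(\beta_1+\beta_2)/2$.

The nonzero values of $J^r$ are bounded below, $|\omega|+H$ is increasing, and $H\mathbf 1_{\mathcal A}=0$. So FKG gives, for $\beta_2\le b\le b_*$,
$$\frac{d}{db}\phi_b(\mathcal A)\ge c\operatorname{Cov}_b(|\omega|,\mathbf 1_{\mathcal A})\ge c\,\phi_b(\mathcal A)\phi_b(H)\ge c\,\phi_b(\mathcal A)\phi_{b_*}(H).$$
By (S) and Jensen's inequality, $\phi_{\beta_1}(\mathcal A)\ge e^{-C\phi_{b_*}(H)}$. Therefore
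$$\phi_{\beta_2}(\mathcal A)\le\phi_{\beta_1}(\mathcal A)e^{-c\phi_{b_*}(H)}\le\phi_{\beta_1}(\mathcal A)^{1+c'}.$$
Letting $\Lambda\uparrow\mathbb Z^d$ proves (8).

*Step 3.* For $T\supset F$, combine (7), (8), GKS and Hölder's inequality:
$$c|T|^{1/2}\le\sum_{v\in\partial T}(m^F_v)^p\le\Big(\sum_{v\in\partial T}(m^F_v)^2\Big)^{p/2}(2d|T|)^{1-p/2}.$$
This proves (b) with $\kappa=1-1/p$.

For (a), apply (7) to $T=F\cup B$, where $B$ is the ball of radius $QN-1$ about $u$. The vertices of $\partial F$ contribute at most $2dN$. For large $Q$, those of $\partial B\setminus F$ therefore contribute at least $c|\partial B|$. One of them has $m_z^F\ge c$.

*Proof for $d=1$.* Here $\alpha<1$. Take $\delta$ from Lemma 5 at $\beta_1$. Call $v$ *clear* if (6) holds, and *very clear* if it holds with $\delta/16$. Clear sites have $m_v^F\ge c$.

Every non-clear site is the left end of an interval in which $F$ has density greater than $\delta$. Working from left to right, we can cover any set of non-clear sites by disjoint such intervals with left ends in that set. So there are at most $N/\delta$ non-clear sites. With $Q\ge16/\delta+1$, this proves (a) and the first part of (c).

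If $a$ is very clear, at most $n/8$ sites of $[a,a+n)$ are non-clear. Indeed, a covering interval of length $j$ satisfies $\delta j<\delta(n+j)/16$, so it lies in $[a,a+2n)$. The total length of the covering intervals is thus at most $\delta^{-1}(\delta/16)\,2n$.

For $u\in F$, let $y\ge u$ maximise $|F\cap[u,y]|-\delta(y-u)/16$. Then $y\in F$, $y-u\le16N/\delta$, and $y+1$ is very clear. The $k$ given points thus yield very clear sites $a_1,\dots,a_k\in\partial F$ for which the intervals $[a_i,a_i+N)$ are disjoint.

Fix a finite $T\supset F$. If $a_i\notin T$, then $a_i$ contributes at least $c$ to the first sum in $D(F)$. Otherwise let $n_i\ge2$ be the least $n\ge1$ with $|T\cap[a_i,a_i+n)|\le n/2$. By minimality, equality holds. So $T$ and $T^c$ each contain at least $3n_i/8$ clear sites of $[a_i,a_i+n_i)$. The edges between these sites contribute at least $cn_i^{1-\alpha}$ to the second sum.

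If some $n_i>N$, the total is at least $cN^{1-\alpha}$. Otherwise the $k$ contributions are disjoint, and the total is at least $ck$. ∎

When $h>0$, we instead define $m_v^F=\tanh h$ for $v\notin F$. Part (a) then holds trivially. In both cases, $m_v^F$ is a lower bound for the magnetisation at $(\beta,h)$ on $\mathbb Z^d\setminus F$.

## 5. A walk expansion for two copies

From now on $(\beta,h)$ is as in Theorem 1. Let $\sigma,\sigma'$ be independent samples of the plus state, with joint law $\mathbb P$ and expectation $\mathbb E$. Put $K_{uv}=\beta J_{uv}$. Add a ghost vertex $\mathfrak g$ with $\sigma_{\mathfrak g}=\sigma'_{\mathfrak g}=1$ and $K_{u\mathfrak g}=h$. Set
$$t=\frac{\sigma+\sigma'}2,\qquad q=\frac{\sigma-\sigma'}2,\qquad\tau=\sigma\sigma'.$$
Then $t_u^2=\mathbf 1_{\tau_u=1}$, $q_u^2=\mathbf 1_{\tau_u=-1}$, $t_uq_u=0$ and $G(x)=2\mathbb E[q_0q_x]$.

For $e=uv$ let $s_e=t_ut_v+q_uq_v$. The joint Boltzmann factor of $e$ is
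$$B_e=e^{2K_es_e}=E_e+s_e\sinh(2K_e),\qquad E_e=\cosh^2K_e+\tau_u\tau_v\sinh^2K_e .$$

The following expansion is in the spirit of the backbone of a random current [2].

**Walks.** Order the edges at each lattice vertex as follows. The ghost edge comes first, and *longer lattice edges come before shorter ones*. Ties are broken in a translation-invariant way.

A *walk* starts at $0$ with no edge revealed. From its current position $u$ it may traverse any unrevealed lattice edge $uv$. This step reveals $uv$ and all earlier unrevealed edges at $u$. The latter edges are called *skipped*.

Let $F(\gamma)$ be the vertex set of a walk $\gamma$, and let $\gamma v$ be its extension by a step to $v$. No edge is traversed twice, so a walk with at most $N$ vertices has at most $N^2$ steps. Define
$$X_\gamma=\prod_{e\text{ traversed}}\frac{\sinh 2K_e}{B_e}\prod_{e\text{ skipped}}\frac{E_e}{B_e}.$$
Since $|\log(E_e/B_e)|\le4K_e$, this is a positive continuous function of the spins. If $\gamma$ ends at $u$, then
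$$cJ_{uv}X_\gamma\le X_{\gamma v}\le CJ_{uv}X_\gamma.\tag{9}$$
For such a walk put
$$w^\pm(\gamma)=\mathbb E[X_\gamma;\ \tau\equiv\pm1\text{ on }F(\gamma)],\qquad W(\gamma)=\mathbb E[X_\gamma t_u;\ \tau\equiv1\text{ on }F(\gamma)].$$

**Lemma 7.** *Let $\gamma$ end at $u$. Then $\sum_vW(\gamma v)\le W(\gamma)$, and for $x\ne u$,*
$$\mathbb E[X_\gamma q_uq_x;\ \tau\equiv-1\text{ on }F(\gamma)]=\sum_v\mathbb E[X_{\gamma v}q_vq_x;\ \tau\equiv-1\text{ on }F(\gamma v)].\tag{10}$$
*Both sums run over the allowed steps.*

*Proof.* Let $U$ be the set of unrevealed edges at $u$. Telescoping gives the uniformly convergent identity
$$1=\prod_{e\in U}\frac{E_e}{B_e}+\sum_{e\in U}\frac{s_e\sinh2K_e}{B_e}\prod_{e'\in U,\ e'<e}\frac{E_{e'}}{B_{e'}}.$$
Insert it into $W(\gamma)$ and into the left side of (10).

The first term contributes zero. Indeed, the resulting integrand is $\prod_{e\ni u}B_e^{-1}$ times a function that is odd under $(\sigma_u,\sigma'_u)\mapsto(-\sigma_u,-\sigma_u')$. Its conditional mean given the other spins vanishes by the DLR equations.

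In the other terms use $q_us_{uv}=q_u^2q_v$ and $t_us_{uv}=t_u^2t_v$. The lattice edges give the stated sums. The ghost edge contributes zero in (10), and a nonnegative term to $W(\gamma)$. ∎

**The glued system.** Fix $\gamma$ and write $F=F(\gamma)$. Work in a finite box $\Lambda\supset F$ with plus boundary condition. On the event $\{\tau\equiv1\text{ on }F\}$, the joint Boltzmann weight times $X_\gamma$ is, up to a constant, the weight of the following ferromagnetic system.

- It has one copy of each vertex of $F$, and two copies $v,v'$ of every other vertex, including the ghost.
- Each unrevealed edge appears in both copies.
- Each skipped edge $uv$ with $u\in F$ and $v\notin F$ gives a *rung* $vv'$ with coupling $\operatorname{artanh}(\tanh^2K_{uv})$.

Revealed edges with both ends in $F$ contribute only constants.

On the event $\{\tau\equiv-1\text{ on }F\}$, replace $\sigma'$ by $-\sigma'$. We obtain the same system and the same constant, but with the frozen spins of the second copy equal to $-1$. Hence
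$$\frac{w^-(\gamma)}{w^+(\gamma)}=\lim_{\Lambda\uparrow\mathbb Z^d}\frac{Z^{+-}}{Z^{++}}.\tag{11}$$

GKS for the glued system gives $0\le W(\gamma)\le w^+(\gamma)$. It also gives, for an allowed step from $u$ to $v\notin F$,
$$W(\gamma v)=\mathbb E[X_{\gamma v}t_v;\ \tau\equiv1\text{ on }F]\ge cJ_{uv}\,m_v^F\,w^+(\gamma).\tag{12}$$
To see this, note that the measure $X_{\gamma v}\mathbf 1\{\tau\equiv1\text{ on }F\}\,\mathbb P$ has mass at least $cJ_{uv}w^+(\gamma)$ by (9). All edges revealed by $\gamma v$ touch $F$. So the normalised measure is again a limit of ferromagnets containing two intact copies of the model outside $F$. Under it, $\sigma_v$ and $\sigma'_v$ have means at least $m_v^F$.

**Lemma 8.** *Let $F=F(\gamma)$. If $h>0$, then $w^-(\gamma)\le(\cosh2h)^{1-|F|}w^+(\gamma)$. If $h=0$, then $w^-(\gamma)\le e^{-cD(F)}w^+(\gamma)$.*

*Proof.* We bound $\Psi=\log(Z^{++}/Z^{+-})$ from below, uniformly in $\Lambda$, and use (11).

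Let $h>0$. At least $|F|-1$ ghost edges are skipped, and each gives a rung between the two ghosts. By Lemma 3, deleting all other couplings does not increase $\Psi$. Each of these rungs contributes $2\operatorname{artanh}(\tanh^2h)=\log\cosh2h$.

Let $h=0$. Apply Lemma 3 with $\lambda=\beta_1/\beta$. By GKS, $\mu_v,\mu_{v'}\ge m_v^F$ for $v\notin F$. Given an allowed set $S$, put
$$T=F\cup\{v\in\mathbb Z^d\setminus F:\ v\in S\text{ or }v'\notin S\}\subset\Lambda .$$
Every $v\notin T$ has $v\notin S$ and $v'\in S$.

If $u\in T\setminus F$ and $v\notin T$, then $S$ cuts at least one copy of $uv$. So the weight of the cut is at least $\beta$ times the second sum in the definition of $D(F)$. By (2), that sum also controls $\sum(m_v^F)^2$ over those $v\in\partial T$ with a nearest neighbour in $T\setminus F$.

Every other $v\in\partial T$ has a nearest neighbour $u\in F$. If $uv$ is skipped, its rung $vv'$ is cut. If $uv$ is unrevealed, one of $uv$ and $uv'$ is cut, and $\mu_u\ge cm^F_v$ by (2). Either way we find a cut edge of weight at least $c(m_v^F)^2$. These edges are distinct for distinct $v$.

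Thus every cut has weight at least $cD(F)$. ∎

## 6. Summing over walks

Let $\Gamma_N(x)$ be the set of walks with exactly $N$ distinct vertices that end at $x$ and visit $x$ only once. Put
$$g_N(x)=\sum_{\gamma\in\Gamma_N(x)}w^-(\gamma).$$
Note that $g_1$ is supported at $0$, and that $g_N(0)=0$ for $N\ge2$.

**Proposition 9.** *There is $\kappa>0$ such that $g_N(x)\le Ce^{-cN^\kappa}J(x)$ for all $N\ge2$ and $x\neq0$.*

*Proof.* Fix $N$. We consider only walks with at most $N$ vertices.

*Step 1: a killed random walk.* Put $p(\gamma,v)=W(\gamma v)/W(\gamma)$, or $0$ if $W(\gamma)=0$. By Lemma 7 these are substochastic transition probabilities. Let $P(\gamma)$ be their product along $\gamma$. Then $W(\gamma)\le P(\gamma)$.

Let $\gamma$ end at $u$, and take $z\notin F(\gamma)$ from Proposition 6(a). The edge $uz$ can be revealed only by a step from $u$, and such a step also reveals all longer edges at $u$. So $uz$ is unrevealed in each of two cases:

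- $\gamma$ visits $u$ only once;
- some lattice edge at $u$ of length greater than $QN$ is unrevealed.

In both cases (12) gives $W(\gamma)\ge W(\gamma z)\ge cN^{-d-\alpha}w^+(\gamma)$. Also, $W(\gamma v)\le CJ_{uv}w^+(\gamma)$ by (9). Hence, with $M=CN^{d+\alpha}$,
$$w^+(\gamma)\le MP(\gamma)\quad\text{for }\gamma\in\Gamma_N(x),\tag{13}$$
$$p(\gamma,v)\le MJ_{uv}\quad\text{for }|u-v|>QN.\tag{14}$$

*Step 2: a local bound.* We claim that any substochastic transition probabilities satisfying (14) obey
$$\sum_{\gamma\in\Gamma_N(x)}P(\gamma)\le CN^CJ(x).\tag{15}$$
The left side is the probability that the $N$-th distinct vertex of the killed walk is $x$. Choose $L$ with $QN\le L\le CN^C$ and $M\sum_{|y|>L}J(y)\le N^{-2}$. If $|x|\le2N^2L$, then (15) follows from (1).

Otherwise, call a step *long* if its length exceeds $L$. The long steps sum to a point within $N^2L$ of $x$, so one of them has length at least $|x|/(2N^2)$. The probability of making long steps $y_1,\dots,y_j$ at prescribed times is at most $\prod_iMJ(y_i)$.

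There are at most $N^2$ choices for the time of a longest step. Summing over the times and values of the other long steps costs a factor at most $(1+N^{-2})^{N^2}\le e$. Given these, the longest step has at most $(2N^2L+1)^d$ possible values. Each has weight at most $CMN^{2(d+\alpha)}J(x)$. This proves (15).

*Step 3: $h>0$ or $d\ge2$.* Lemma 8 and Proposition 6(b) give $w^-(\gamma)\le e^{-cN^\kappa}w^+(\gamma)$ for all $\gamma\in\Gamma_N(x)$. Now use (13) and (15).

*Step 4: $h=0$ and $d=1$.* We show that the killed walk is very likely to visit many well-separated points. Put $\kappa=(1-\alpha)/(1+\alpha)$ and $k=\lceil N^\kappa\rceil$.

A *trial* is a step made from a vertex at its first visit. A walk in $\Gamma_N(x)$ makes exactly $N-1$ trials. Until there have been $k$ successes, a trial *succeeds* if it lands at distance greater than $QN$ from the landing points of all earlier successes. After that, every trial succeeds. Let $s(\gamma)$ be the number of successes.

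Since $k\le2N^{1-\alpha}$, Proposition 6(c) and Lemma 8 give $a>0$ such that
$$w^-(\gamma)\le\big(e^{-ak}+e^{-as(\gamma)}\big)w^+(\gamma).\tag{16}$$

Consider a trial from $u$ before the $k$-th success, with current vertex set $F$. Let $R=4QkN$. By Proposition 6(c), at least $R$ sites $v$ within distance $R$ of $u$ have $m_v^F\ge c$ and would give a success. These sites lie outside $F$, and the edges $uv$ are unrevealed. By (12), each is chosen with probability at least $cR^{-1-\alpha}$.

So at every trial, the probability of an unsuccessful step is at most $1-\rho$, where $\rho=c(kN)^{-\alpha}$. Note that $\rho N\ge cN^\kappa$.

Put $\zeta=1-\rho(1-e^{-a})\ge e^{-a}$. At each trial, multiply $p(\gamma,v)$ by $\zeta^{-1}e^{-a}$ for a success and by $\zeta^{-1}$ otherwise. The new transition probabilities are substochastic and satisfy (14) with $e^aM$ in place of $M$. Applying (15) to them gives
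$$\sum_{\gamma\in\Gamma_N(x)}e^{-as(\gamma)}P(\gamma)\le CN^C\zeta^{N-1}J(x)\le Ce^{-cN^\kappa}J(x).$$
Together with (13), (15) and (16), this proves the proposition. ∎

## 7. Proof of Theorem 1

Start from the trivial walk and iterate (10), stopping when the walk hits $x$ or has $N$ vertices. There are at most $N^2$ iterations, and all sums converge absolutely by (9). The walks that have not hit $x$ contribute at most $\sum_yg_N(y)$ in absolute value. This tends to zero by Proposition 9. Therefore, for all $x$,
$$G(x)=2\sum_{N\ge1}g_N(x).\tag{17}$$

**Two-sided bound.** Proposition 9 and (17) give $G(x)\le CJ(x)$ for $x\ne0$. The one-step walk gives
$$G(x)\ge cJ(x)\,\mathbb P(\tau_0=\tau_x=-1)\ge c'J(x),$$
since single-site conditional probabilities are bounded below.

**Asymptotics.** Assume $J(x+y)/J(x)\to1$ for each $y$. Let $b_N=\sum_yg_N(y)$. By (17), $\sum_Nb_N=\chi/2$. We claim that for each fixed $N\ge2$,
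$$\lim_{|x|\to\infty}\frac{g_N(x)}{J(x)}=2\beta\sum_{N_1+N_2=N}b_{N_1}b_{N_2}.\tag{18}$$

Every $\gamma\in\Gamma_N(x)$ has a step of length at least $|x|/N^2$. By (9), $w^-(\gamma)$ is at most the product of $CJ(y)$ over its steps $y$. Fix $R$. The walks with at least two steps longer than $R$ then have total weight at most $C_NJ(x)\sum_{|y|>R}J(y)$.

For large $x$, each remaining walk consists of a walk $\gamma_1$ from $0$ to some $u$, one long step $uv$, and the translate by $v$ of a walk $\gamma_2$. Both $\gamma_1$ and $\gamma_2$ have steps of length at most $R$, and the two pieces are at distance at least $|x|/2$.

The step $uv$ is allowed exactly when $\gamma_1$ visits $u$ only once, since an earlier step from $u$ would have skipped $uv$. So these walks correspond bijectively to pairs $\gamma_i\in\bigcup_y\Gamma_{N_i}(y)$ with $N_1+N_2=N$ and all steps of length at most $R$. There are finitely many such pairs.

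Fix one pair. The function $X_\gamma/\sinh(2K_{uv})$ differs from the product of $X_{\gamma_1}$ and the translate of $X_{\gamma_2}$ only in two kinds of factors:

- those of edges of length at least $|x|/2$ touching $F(\gamma)$, whose product tends to $1$ uniformly in the spins;
- that of the ghost edge at $u$, which equals $1$ when $\tau_u=-1$.

The plus state is extremal and translation invariant, hence mixing. So $\mathbb P$ is mixing too. Also $\sinh(2K_{uv})/J(x)\to2\beta$. It follows that
$$w^-(\gamma)/J(x)\to2\beta\,w^-(\gamma_1)\,w^-(\gamma_2).$$
Summing over pairs and then letting $R\to\infty$ proves (18).

By Proposition 9, dominated convergence applies in (17). We conclude that
$$\lim_{|x|\to\infty}\frac{G(x)}{J(x)}=4\beta\Big(\sum_Nb_N\Big)^2=\beta\chi^2 .\qquad∎$$
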